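# The circular law at logarithmic bandwidth for arbitrary entry distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an $N\times N$ matrix with independent centered entries whose variances form a doubly stochastic matrix bounded by $1/W$. Assume that this variance profile is symmetric, or that it is bounded below on a diagonal band. We prove the almost sure circular law whenever $W/\log N\to\infty$. The normalized entries may have any fixed real or complex law of unit variance. For scalar band matrices with Rademacher entries, the previous best condition was $W\ge N^{\alpha}$ with $\alpha>0.9206\ldots$.

## 1. Introduction

Let $S=(s_{ij})$ be an $N\times N$ doubly stochastic matrix with $s_{ij}\le 1/W$, where $W=W_N\le N$. Let
$$X_{ij}=\sqrt{s_{ij}}\,\xi_{ij},$$
where the $\xi_{ij}$ are independent complex random variables such that

$$\mathbb E\xi_{ij}=0,\qquad \mathbb E|\xi_{ij}|^2=1,\qquad \{|\xi_{ij}|^2\}_{N,i,j}\text{ is uniformly integrable.}\tag{H}$$

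Copies of any fixed centered law of unit variance satisfy (H). The *circular law* is the weak convergence of the empirical eigenvalue measure $\mu_X$ to the uniform measure on the unit disk. That measure has logarithmic potential
$$U(z)=\tfrac12(|z|^2-1)\quad(|z|\le1),\qquad U(z)=\log|z|\quad(|z|\ge1).$$

### Previous results

Following [JJLO] and [Ti], Han [H1, Theorem 1.6] proved the circular law for Gaussian entries and symmetric or transitive profiles when $W\ge N^{2/3+c}$. His Theorem 1.7 treats bounded densities at larger powers of $N$.

The best result for continuous laws is due to Han and Song [HS, Theorem 1.1]. They allow every doubly stochastic profile and every $W\to\infty$, provided that
$$\int_0^1\sup_w\mathbb P(|\xi-w|\le r)\,\frac{dr}r<\infty .$$
This condition excludes every law with an atom. They also show that atoms can be a real obstruction. For every $\alpha<1/3$, the circular law fails for a three-point law and some doubly stochastic profiles with $W\ge N^\alpha$.

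For discrete entries and polynomially small $W/N$, the known results use special one-dimensional geometries and real subgaussian laws.

- For cyclic block-tridiagonal matrices with full i.i.d. blocks, $W/\log N\to\infty$ suffices [H2, Theorem 2.8]. As explained there, the proof depends on the full blocks.
- For scalar bands, the best result is [H1, Theorem 1.12]. Even for the flat Rademacher band it needs $W\ge N^{\alpha}$ with $\alpha>0.9206\ldots$.

### The new result

Fix $c_0\in(0,1]$. We say that $S$ has a **connected core** if $[N]$ is partitioned into cells of size at least $c_0W$, and there is a tree on the set of cells, such that $s_{ij}\ge c_0/W$ whenever $i,j$ lie in the same cell or in adjacent cells.

For a suitable $c_0$, this holds if $s_{ij}\ge c/W$ for $|i-j|\le cW$. It also holds for the usual band profiles in any fixed dimension. Away from the core the profile is arbitrary.

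**Theorem 1.** *Assume (H) and $W/\log N\to\infty$. Suppose that*

*(a) $S$ is symmetric, or*

*(b) $S$ has a connected core.*

*Then for every $z\ne0$ and $\varepsilon>0$ there is $c>0$ such that, for all large $N$,*
$$\mathbb P\Big(\Big|\frac1N\log|\det(X-z)|-U(z)\Big|>\varepsilon\Big)\le e^{-cW}.\tag{1}$$
*Moreover, the circular law holds almost surely, under any coupling of the matrices.*

In the symmetric case of [H1, Theorem 1.6], this replaces $N^{2/3+c}$ by a logarithm and Gaussian entries by arbitrary ones. It covers random signs on any regular graph of degree $\gg\log N$, with the two orientations of each edge signed independently. It also contains the circular laws of [H1, Theorem 1.12] and [H2, Theorem 2.8], without their assumption of real subgaussian entries.

**Sharpness and scope.** By the example of [HS], hypotheses (a) and (b) cannot simply be dropped.

The bandwidth condition for (1) is optimal up to a factor $\log\log N$. To see this, let $W=m^2\to\infty$, let $S$ consist of $N/W$ flat diagonal blocks, and use Rademacher entries. All row sums of a given block equal $1$ with probability at least $(c/m)^W\ge W^{-W}$. So if $W\log W\le\frac12\log N$, then $\det(X-1)=0$ with probability tending to one.

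We do not decide whether the circular law itself holds for discrete entries at every $W\to\infty$ under (a) or (b). Nor do we treat nonsymmetric transitive profiles without a core.

### Method and tools

The proof uses no least singular value estimate. It has three steps.

1. We compare $\det(X-z)$ with the determinant of a matrix that has Gaussian noise on a small random fraction of its entries. The price is that a small fraction of the rows and columns is corrupted. This step builds on the comparison with lazy variables due to Halász [Ha] and Kahn, Komlós and Szemerédi [KKS]; see also Hunter, Kwan and Sauermann [HKS].
2. We bound the noisy determinant below by a capacity, adapting Gurvits's method of stable polynomials [G1].
3. We estimate the capacity by reducing it to a permanent. Permanents and inequality (T2) below are also used to identify $U$ in [HS].

Besides standard concentration inequalities, we use the following facts.

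**(T1)** (Talagrand; see [Ta, Theorem 2.1.13].) A convex 1-Lipschitz function of independent complex variables bounded by $\varrho$ deviates from its mean by more than $s$ with probability at most $Ce^{-cs^2/\varrho^2}$.

**(T2)** (Schrijver [Sc], Gurvits [G2].) If $(a_{ij})$ has positive entries and $B$ is doubly stochastic, then
$$\log\operatorname{per}(a_{ij})\ge\sum B_{ij}\log\frac{a_{ij}}{B_{ij}}+\sum(1-B_{ij})\log(1-B_{ij}).$$

**(T3)** (See [Wa].) A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. Setting a variable equal to a real number, or differentiating in a direction with nonnegative coordinates, gives a stable polynomial or zero.

**(T4)** (See [BC].) For a normalized complex Ginibre matrix shifted by $z$, the expected singular value distribution converges, with all moments, to a compactly supported measure $\nu_z$. It satisfies $\int\log s\,d\nu_z(s)=U(z)$.

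Throughout, $z\neq0$ is fixed, $t=|z|^2$, and $N$ is large. "Complex Gaussian" means centered and circular.

## 2. Creating Gaussian noise

Identify $\mathbb C$ with $\mathbb R^2$ and let $\theta\sim N(0,2I_2)$. Then
$$\phi(w):=e^{-|w|^2}=\mathbb E e^{i\langle\theta,w\rangle}.$$

**Lemma 2.** *Let $\psi(v)=\int(1-\cos\langle v,w\rangle)\,\nu(dw)$ for a finite measure $\nu$, and let $m=\mathbb E\psi(\theta)$. For every integer $k\ge80$,*
$$\mathbb Ee^{-\psi(\theta)/k^2}\ge\big(1+c_*\min(k,m/k)\big)\,\mathbb Ee^{-\psi(\theta)},$$
*where $c_*\in(0,1]$ is an absolute constant.*

*Proof.* The case $m=0$ is trivial. Suppose that $0<m\le240^2$. If $g$ is a centered real Gaussian and $a=\mathbb E\cos g$, then
$$\mathbb E(1-\cos g)^2=\tfrac32-2a+\tfrac12a^4\le3(1-a)^2 .$$
Minkowski's inequality gives $\mathbb E\psi^2\le3m^2$. By the Paley–Zygmund and Markov inequalities, $m/2\le\psi\le24m$ with probability at least $1/24$. Since $e^{-\psi/k^2}-e^{-\psi}\ge\frac12\psi e^{-\psi}$, the two expectations differ by at least $cm$. This proves the claim in this case.

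Now let $m>240^2$. The function
$$\sqrt{\psi(v)}=2^{-1/2}\|1-e^{i\langle v,\cdot\rangle}\|_{L^2(\nu)}$$
is even, continuous and subadditive. Hence $\psi(\theta)\le(|\theta|+1)^2\max_{|v|\le1}\psi(v)$, so this maximum is at least $m/9$.

Put $r=\min(k,\lfloor\sqrt m/3\rfloor)$. For $l=0,\dots,r$, choose $v_l$ with $|v_l|\le1$ and $\psi(v_l)=l^2$. By evenness,
$$\mathbb Ee^{-\psi(\theta-v_l)}=e^{-|v_l|^2/4}\,\mathbb E\big[e^{-\psi(\theta)}\cosh(\langle\theta,v_l\rangle/2)\big]\ge e^{-1/4}\,\mathbb Ee^{-\psi(\theta)} .$$
On the other hand, with $s=\sqrt{\psi(\theta)}$,
$$\psi(\theta-v_l)\ge(s-l)^2\ge\tfrac12(s-l)^2+s^2/k^2-2 .$$
Thus $\sum_le^{-\psi(\theta-v_l)}\le4e^2e^{-\psi(\theta)/k^2}$. The ratio of the two expectations in the lemma is therefore at least
$$\frac{r+1}{40}\ge1+\frac{\min(k,\sqrt m)}{240}\ge1+\frac{\min(k,m/k)}{240}.\qquad\square$$

Fix $\gamma\in(0,1/20)$ and put $k=\max(80,\lceil2/(c_*\gamma)\rceil)$.

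Call a variable $\zeta$ *$\lambda$-spread* if $\mathbb P(|\zeta-\zeta'|\ge1)\ge\lambda$, where $\zeta'$ is an independent copy. Let $\omega$ have the law of $\zeta-\zeta'$ conditioned on this event. The *lazy version* $\tilde\zeta$ is the sum of a Poisson number, with mean $\lambda/(2k^2)$, of independent copies of $\omega$. It is $\lambda/(2k^2)$-spread, because $\tilde\zeta-\tilde\zeta'$ consists of exactly one jump with at least that probability.

**Lemma 3.** *Let $\zeta_1,\dots,\zeta_N$ be $\lambda$-spread and let $0<q\le\lambda/(16k^2)$. Let $\chi_j$ be Bernoulli$(q)$ variables, $g_j$ standard complex Gaussians, and $\Gamma$ a complex Gaussian of any variance. Assume all variables are independent. For $b_0,\dots,b_N\in\mathbb C$, put $\Xi=b_0+\sum_{j\ge1}b_j\zeta_j$. Then*
$$\mathbb E\phi(\Gamma+\Xi)\le(1-\gamma)\,\mathbb E\phi\Big(\Gamma+\Xi+\sum_{j\ge1}\chi_jb_jg_j\Big)+\gamma\,\mathbb E\phi\Big(\Gamma+\sum_{j\ge1}b_j\tilde\zeta_j\Big).$$
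*If the $\zeta_j$ are centered with unit variance, the sum of the $\chi_jb_jg_j$ may be extended to $j\ge0$.*

*Proof.* If $\Gamma$ has variance $v$, then
$$\mathbb E\phi(w+\Gamma)=\frac{\phi(w/\sqrt{1+v})}{1+v}\ge\frac{\phi(w)}{1+v}.\tag{2}$$
By the equality in (2), we may rescale the $b_j$ and assume $\Gamma=0$.

Let $\rho=\mathbb E\phi(\Xi)$ and $\tilde\rho=\mathbb E\phi(\sum b_j\tilde\zeta_j)$, and define
$$\psi(v)=\frac\lambda2\sum_{j\ge1}\mathbb E\big(1-\cos\langle v,b_j\omega_j\rangle\big).$$
Applying $|a|\le e^{-(1-|a|^2)/2}$ to each characteristic function gives $\rho\le\mathbb Ee^{-\psi(\theta)}$. Also $\tilde\rho=\mathbb Ee^{-\psi(\theta)/k^2}$. By Lemma 2,
$$\gamma(\tilde\rho-\rho)\ge2\rho\min(1,m/k^2).\tag{3}$$
Since $|\omega_j|\ge1$, we also have
$$D:=\sum_{j\ge1}\min(1,|b_j|^2)\le4m/\lambda .$$

Let $v=\sum\chi_j|b_j|^2$ and $a=\mathbb E[v/(1+v)]$. By (2), the first expectation on the right side of the lemma is at least $(1-a)\rho$. It therefore suffices to prove
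$$a\rho\le\gamma(\tilde\rho-\rho).\tag{4}$$
Without the term $j=0$, we have $a\le\min(1,qD)\le\min(1,m/k^2)$, and (3) gives (4).

To include $j=0$, we use
$$\min(1,|b_0|^2)\le4(1-\rho)+2D\le4(\tilde\rho-\rho)+4m+2D.$$
The first inequality is trivial if $D\ge1$. Otherwise it follows by taking expectations in
$$\min(1,|b_0|^2)\le4(1-\phi(\Xi))+2|\Xi-b_0|^2 .$$
The second inequality uses $1-\tilde\rho\le m$. Hence
$$a\le\min\big(1,q(3D+4m)\big)+4q(\tilde\rho-\rho)\le\min(1,m/k^2)+\tfrac\gamma2(\tilde\rho-\rho),$$
and (3) again gives (4). $\square$

The variables $|\xi_{ij}-\xi_{ij}'|^2$ are uniformly integrable and have mean 2. So all $\xi_{ij}$ are $\lambda$-spread for one fixed $\lambda>0$. Set
$$q=\frac{\lambda}{32k^4},\qquad\kappa=q^4,\qquad f=1-(1-\gamma)^2,\qquad p=q(1-f).$$

Label each index independently: it belongs to $F$ with probability $f$, to $L$ with probability $p$, and otherwise to neither set. For $i\ne j$, let $e_{ij}=e_{ji}$ be independent Bernoulli$(\kappa)$ variables, independent of the labels. All these variables are independent of $X$. Define
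$$T_{ii}=t\,\mathbf 1_{i\in L},\qquad T_{ij}=s_{ij}e_{ij}\mathbf 1_{\{i,j\}\not\subset F}\quad(i\ne j).\tag{5}$$

**Proposition 4.** *On an extended probability space there are random matrices $Y,G$ with the following properties.*

1. *$Y_{ij}=(X-z)_{ij}$ whenever $i,j\notin F$.*
2. *Conditionally on a $\sigma$-field determining $X,Y,F,L$ and the $e_{ij}$, the entries of $G$ are independent complex Gaussians with variances at least $T_{ij}$.*
3. *For every $r>0$,*
$$\mathbb E\phi\big(\det(X-z)/r\big)\le\mathbb E\phi\big(\det(Y+G)/r\big).$$

*Proof.* Let $R,J$ be independent random subsets of $[N]$, each containing every index independently with probability $\gamma$. All variables $\chi,\chi'$ below are Bernoulli$(q)$, and all $g,g'$ are standard complex Gaussians.

Given the other rows, the determinant is linear in row $i$. Apply the second form of Lemma 3, with $\Gamma=0$, to the rows one at a time. The expectation of $\phi(\det/r)$ does not decrease when $X-z$ is replaced by the matrix with entries
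$$\begin{cases}(X-z)_{ij}+\chi_{ij}\sqrt{s_{ij}}\,g_{ij}+\mathbf 1_{i=j}\,\chi_i\,z\,g_i,&i\notin R,\\ \sqrt{s_{ij}}\,\tilde\xi_{ij},&i\in R.\end{cases}$$

Condition on $R$ and all the $\chi$ variables. The columns are now independent. Column $j$ is the sum of a deterministic vector, a complex Gaussian vector, and a vector $(\sqrt{s_{ij}}\,\zeta_{ij})_i$ with independent $\lambda/(2k^2)$-spread variables $\zeta_{ij}$.

Apply the first form of Lemma 3 to the columns one at a time, with $\Gamma$ coming from the Gaussian vector. A column $j\notin J$ receives additional noise $(\chi'_{ij}\sqrt{s_{ij}}\,g'_{ij})_i$. A column $j\in J$ keeps its Gaussian vector, and its other two parts are replaced by $(\sqrt{s_{ij}}\,\tilde\zeta_{ij})_i$.

Let $G$ collect the terms containing a $g$ or $g'$ variable, and let $Y$ be the rest. Take
$$F=R\cup J,\qquad L=\{i\notin F:\chi_i=1\},\qquad e_{ij}=\chi_{ij}\chi_{ji}\chi'_{ij}\chi'_{ji},$$
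and condition on everything except the $g,g'$ variables. If $\{i,j\}\not\subset F$, then $i\notin R$ or $j\notin J$. This gives the variance bound in property 2. $\square$

## 3. A lower bound for Gaussian determinants

Let $Y$ be an $N\times N$ matrix, $T$ a nonnegative matrix, and $0<\eta<1/2$. For $x\in(0,\infty)^N$ define
$$\Psi(x)=\log\det\big(Y^*\operatorname{diag}(x)Y+\eta^2\operatorname{diag}(T^{\mathsf T}x)\big)-\sum_i\log x_i.\tag{6}$$

**Lemma 5.** *Let $Y,T$ be deterministic, and let $G$ have independent complex Gaussian entries with variances at least $T_{ij}$. If $\Psi_*=\inf_x\Psi(x)>-\infty$, then*
$$\mathbb P\big(\log|\det(Y+G)|^2\le\Psi_*-4\eta N\big)\le e^{-c\eta^2N},$$
*where $c>0$ is absolute.*

*Proof.* Since $\Psi$ increases with $T$, we may assume that the variances equal $T_{ij}$. Put $\Phi_0=\mathbb E|\det(Y+\sqrt\eta\,G)|^2$.

*Step 1: $\log\Phi_0\ge\Psi_*-\eta N$.* Let $Y_i$ be row $i$ of $Y$. For $\epsilon>0$, let $D_i=\operatorname{diag}(T_{ij})_j+\epsilon I$, and define
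$$\Theta_0(x,v)=\det\Big(\epsilon I+\sum_ix_iY_i^*Y_i+\sum_iv_iD_i\Big).$$
If all variables lie in the upper half-plane, the matrix has positive definite imaginary part. So $\Theta_0$ is stable. It is affine in each $x_i$. By Cauchy–Binet its coefficients are nonnegative, and each $v_1\cdots v_l$, $0\le l\le N$, has a positive coefficient. Set
$$\Theta_l=(\partial_{x_l}+\eta\,\partial_{v_l})\Theta_{l-1}\big|_{x_l=v_l=0}.$$
These polynomials are stable by (T3).

Fix positive values of all variables with index greater than $l$, and write $\Theta_{l-1}=\pi_0(v_l)+x_l\pi_1(v_l)$. Let $d=\pi_0'(0)/\pi_0(0)>0$. The polynomial $\pi_0$ has only negative real zeros, so $\pi_0(v)\le\pi_0(0)e^{dv}$ for $v\ge0$.

Stability also gives $\operatorname{Im}(\pi_1/\pi_0)\le0$ on the upper half-plane, since otherwise $x_l=-\pi_0/\pi_1$ would give a zero there. So $\pi_1/\pi_0$ is nonincreasing on $[0,\infty)$. At $x_l=1/(\eta d)$ and $v_l=\eta^2x_l$ we obtain
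$$\frac{\Theta_{l-1}}{x_l}\le e^{dv_l}\Big(\frac{\pi_0(0)}{x_l}+\pi_1(0)\Big)=e^\eta\,\Theta_l .$$
Induction gives
$$\Theta_N\ge e^{-\eta N}\inf_x\frac{\Theta_0(x,\eta^2x)}{\prod x_i}\ge e^{\Psi_*-\eta N}.$$

The constant $\Theta_N$ equals $\partial_{x_1}\cdots\partial_{x_N}\det(\sum x_iA_i)$ with $A_i=Y_i^*Y_i+\eta D_i$. This expression is multilinear in the $A_i$. It equals $|\det Z|^2$ when $A_i=Z_i^*Z_i$ for the rows of a matrix $Z$. By independence of the rows, $\Theta_N\to\Phi_0$ as $\epsilon\to0$.

*Step 2: $\mathbb E\log|\det(Y+G)|^2\ge\log\Phi_0-2\eta N$.* Consider the matrix with rows $Y_i+G_i$ for $i\le l$ and $Y_i+\sqrt\eta\,G_i$ for $i>l$. Let $\Phi_l$ be the expectation of its squared absolute determinant, given the first $l$ rows. Given the first $l-1$ rows, there is a Hermitian seminorm such that
$$\Phi_l=\|Y_l+G_l\|^2,\qquad\Phi_{l-1}=\|Y_l\|^2+\eta\,\mathbb E\|G_l\|^2 .$$
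By subharmonicity, the average of $\log\|Y_l+wG_l\|^2$ over $|w|=1$ is at least $\log\|Y_l\|^2$. Exchanging the roles of the two vectors, it is also at least $\log\|G_l\|^2$.

The variable $\|G_l\|^2$ is a nonnegative combination of standard exponential variables, each of which has expected logarithm greater than $-\log2$. By concavity of the logarithm, $\mathbb E\log\|G_l\|^2\ge\log(\frac12\mathbb E\|G_l\|^2)$. Averaging over $G_l$ therefore gives
$$\mathbb E\log\Phi_l\ge\log\max\big(\|Y_l\|^2,\tfrac12\mathbb E\|G_l\|^2\big)\ge\log\Phi_{l-1}-2\eta .$$
Now sum over $l$.

*Step 3: concentration.* Given all rows but one, the determinant has the form $a+\sigma g$, with $g$ a standard complex Gaussian. Since $\Phi_0>0$, almost surely $(a,\sigma)\ne(0,0)$. When $\max(|a|,\sigma)=1$, both $\mathbb E|a+\sigma g|$ and $\mathbb E|a+\sigma g|^{-1}$ are bounded by an absolute constant.

By scaling and Jensen's inequality, the differences of the row-exposure martingale of $\log|\det(Y+G)|$ have uniformly bounded conditional exponential moments. The martingale Bernstein inequality completes the proof. $\square$

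## 4. Events of high probability

For an $n\times n$ matrix $M$, put $\mathcal L(M)=\log\det(M^*M+\eta^2)$. By Cauchy–Binet,
$$e^{\mathcal L(M)}=\sum_{|I|=|J|}\eta^{2(n-|I|)}|\det M_{IJ}|^2 .\tag{7}$$
We use three properties of $\mathcal L$.

**(L1)** $\mathcal L(M)\ge\mathcal L(M_{VV})+2(n-|V|)\log\eta$ for every index set $V$. This follows by dropping terms in (7).

**(L2)** If $M$ is block triangular with block diagonal part $M_0$, then $\mathcal L(M)\ge\mathcal L(M_0)$. Indeed, the minors using equally many rows and columns from each block agree for $M$ and $M_0$, and the other minors of $M_0$ vanish.

**(L3)** $|\mathcal L(M)-\mathcal L(M')|\le\eta^{-1}\sqrt n\,\|M-M'\|_{\rm HS}$. This follows from the Hoffman–Wielandt inequality for singular values.

**Sampled profiles.** For $i\ne j$ put $\hat s_{ij}=s_{ij}e_{ij}/\kappa$. Let $w_{ij}$ equal
$$0,\qquad\frac1{1-f},\qquad b:=\frac{1-2f}{(1-f)^2}$$
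according as two, one or none of $i,j$ lie in $F$. Then $1-\gamma\le b\le1$ and $w_{ij}\le2$. Given the label of either endpoint, $w_{ij}$ has conditional mean 1.

In case (a), put $S^\circ=S$ and $c_0=1$. In case (b), put $s^\circ_{ij}=1/|I|$ if $i,j$ lie in the same cell $I$, and $s_{ij}^\circ=0$ otherwise. Define matrices with zero diagonal by
$$Q_{ij}=w_{ij}\hat s_{ij},\qquad P_{ij}=w_{ij}s^\circ_{ij}e_{ij}/\kappa .$$
Then $P$ is symmetric, and entrywise
$$P\le c_0^{-2}Q,\qquad P,Q\le C_0T,\qquad C_0:=\frac2{c_0^2\kappa}.\tag{8}$$
Expressions such as $Q(E)$ and $Q(I,J)$ denote sums of entries over $E$ and over $I\times J$. We write $Q(\partial\Omega)=Q(\Omega,\Omega^c)+Q(\Omega^c,\Omega)$.

**Truncation.** Let $\varrho=(W/\log N)^{1/8}\to\infty$. Let $\hat\xi_{ij}$ be $\xi_{ij}\mathbf 1_{|\xi_{ij}|\le\varrho}$, recentered and rescaled to unit variance. By (H), $|\hat\xi_{ij}|\le3\varrho$ and $\max\mathbb E|\xi_{ij}-\hat\xi_{ij}|^2\to0$. Put $\hat X_{ij}=\sqrt{s_{ij}}\,\hat\xi_{ij}$. For a constant $\delta\in(0,1/2)$, let
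$$H=\Big\{i:\sum_j|X_{ij}-\hat X_{ij}|^2>\delta\Big\}.$$

**Configurations.** Fix $\Lambda\ge1$. A *configuration* consists of a set $V\subset[N]$, a partition of $V$ into classes, and numbers $\alpha_i,\beta_i\in[-2\Lambda,2\Lambda]$ for $i\in V$.

Let $\mathrm{In}$ be the set of ordered pairs of distinct indices in the same class. Let $\mathrm{Cut}$ be the set of ordered pairs in different classes. Let $\hat M$ be the $V\times V$ matrix that vanishes on $\mathrm{Cut}$ and otherwise has entries $(\hat X-z)_{ij}e^{(\alpha_i-\beta_j)/2}$.

**Lemma 6.** *For fixed $\eta,\gamma,\Lambda,\delta$, the following hold with probability at least $1-e^{-cW}$.*

**(E1)** *$|F|\le3\gamma N$ and $|H|\le\gamma N$. All row and column sums of $P$ and $Q$ are within $\delta$ of 1. For every $i$, $P(i,L)\ge p/4$.*

**(E2)** *For every $\Omega\subset[N]$, $\ |Q(\Omega,\Omega^c)-Q(\Omega^c,\Omega)|\le\delta\,Q(\partial\Omega)$.*

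**(E3)** *For every configuration, each of the following quantities is at most $\delta N$:*
$$\sum_{\rm Cut}(s_{ij}-\hat s_{ij}),\qquad\sum_{\rm Cut}(|\hat X_{ij}|^2-s_{ij}),$$
$$\sum_{\rm In}(s_{ij}-\hat s_{ij})(\beta_j-\alpha_i),\qquad\log\mathbb Ee^{\mathcal L(\hat M)}-\mathcal L(\hat M).$$
*The expectation is over $\hat X$, with the configuration held fixed.*

*Proof of (E1).* Indices belong to $F$ independently with probability at most $2\gamma$. They belong to $H$ independently with probability $o(1)$. This gives the two size bounds with failure probability $e^{-cN}$.

Given the label of $i$, each sum attached to $i$ has independent terms, whose squared ranges add up to $O(1/W)$. The row and column sums have mean $1-o(1)$, and $P(i,L)$ has mean at least $p/2$. Apply Hoeffding's inequality and a union bound.

*Proof of (E2).* In case (a), $Q$ is symmetric and there is nothing to prove. In case (b) we count cuts, in the spirit of Karger [Ka]. Fix a small $\delta'>0$ and use (E1) with accuracy $\delta'$.

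First let $\bar\Omega$ be a union of cells that cuts $l\ge1$ edges of the tree. There are at most $2N^l$ such sets. By double stochasticity, both $Q(\bar\Omega,\bar\Omega^c)$ and $Q(\bar\Omega^c,\bar\Omega)$ have mean
$$s:=S(\bar\Omega,\bar\Omega^c)=S(\bar\Omega^c,\bar\Omega)\ge c_0^3\,lW.$$
Consider either sum. Changing the label of $i$ changes it by at most $2d_i/\kappa$, where $d_i\le1$ is the $S$-weight of its terms involving $i$. Here $\sum d_i=2s$. Changing one variable $e_{ij}$ changes it by at most $2/\kappa$ times the $S$-weight of one term.

The squares of these bounds add up to $O(s)$. By McDiarmid's inequality, each sum is within $\delta's$ of $s$, except with probability $2e^{-cs}$. A union bound gives this for all $\bar\Omega$.

Next, outside an event of probability $e^{-cW}$, every cell $I$ has at most $|I|/4$ points in $F$. Fix such labels. Let $\Omega'\subset I$ with $1\le|\Omega'|\le|I|/2$. There are at least $|\Omega'||I|/4$ pairs between $\Omega'$ and $I\setminus(\Omega'\cup F)$. By Chernoff's bound, at least $\kappa|\Omega'||I|/8$ of them have $e_{ij}=1$, except with probability $e^{-c|\Omega'|W}$. Each such pair has $Q_{ij}\ge c_0/(2\kappa W)$. A union bound gives
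$$Q(\Omega',I\setminus\Omega')\ge c_0^2|\Omega'|/16\quad\text{for all such }I,\Omega' .$$

Finally, given $\Omega$, let $\bar\Omega$ be the union of the cells in which $\Omega$ has a majority. Let $n=|\Omega\triangle\bar\Omega|$. The last display gives $n\le16c_0^{-2}Q(\partial\Omega)$.

The difference $Q(\Omega,\Omega^c)-Q(\Omega^c,\Omega)$ is the sum, over $i\in\Omega$, of row sum $i$ minus column sum $i$. Also $Q(\partial\bar\Omega)\le Q(\partial\Omega)+4n$. Hence
$$|Q(\Omega,\Omega^c)-Q(\Omega^c,\Omega)|\le2\delta'n+2\delta'\big(Q(\partial\Omega)+4n\big).$$
For small $\delta'$ this proves (E2).

*Proof of (E3).* Fix a configuration. After grouping $(i,j)$ with $(j,i)$, the first three quantities are sums of independent centered terms bounded by $C\varrho^2(s_{ij}+s_{ji})$. Since $\sum s_{ij}^2\le N/W$, each exceeds $\delta N/2$ with probability at most $e^{-cNW/\varrho^4}$.

For the fourth we follow Guionnet and Zeitouni [GZ]. Integrating the positive and negative parts of its second derivative writes $\log(s^2+\eta^2)$ as a difference of two even convex Lipschitz functions. So $\mathcal L(\hat M)$ is a difference of two convex functions of $(\hat\xi_{ij})$, each with Lipschitz constant $O(\sqrt{N/W})$.

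By (T1), $\mathcal L(\hat M)$ is subgaussian with variance proxy $O(N\varrho^2/W)=o(N)$. Hence
$$\log\mathbb Ee^{\mathcal L(\hat M)}\le\mathbb E\mathcal L(\hat M)+o(N),$$
and the fourth quantity obeys the same probability bound as the first three.

Rounding all $\alpha_i,\beta_i$ to a grid of mesh $1/N$ changes each quantity by $o(N)$ deterministically; for the fourth, use (L3). There are $e^{O(N\log N)}$ rounded configurations. The union bound succeeds because $W/\varrho^4=\varrho^4\log N$ and $\varrho\to\infty$. $\square$

## 5. The capacity estimate

Let $Y$ be as in Proposition 4, $T$ as in (5), and $\Psi$ as in (6).

**Proposition 7.** *For every $\eta\in(0,1/2)$ one can choose $\gamma,\Lambda,\delta$ so that, for large $N$, (E1)–(E3) imply*
$$\Psi(x)\ge2NU(z)-4\eta N\qquad\text{for all }x\in(0,\infty)^N .$$

*Proof.* We choose $\gamma$ first, then $\Lambda$, then $\delta$. In this proof, constants in $O(\cdot)$ depend only on $z,\eta,\lambda,c_0$. Put $\ell=\log(C_0/\gamma)$. Then $1\le\ell=O(\log(1/\gamma))$.

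Fix $x$ and let $y=T^{\mathsf T}x$. Its entries are positive by (8) and (E1). Define
$$h_i=\log x_i,\qquad u_{ij}=\log(y_j/x_i),\qquad\sigma_i=u_{ii},\qquad\Sigma=\sum_i\sigma_i,$$
and let $M_{ij}=Y_{ij}e^{-u_{ij}/2}$. Then
$$\Psi(x)=\mathcal L(M)+\Sigma,\qquad u_{ij}=\sigma_j+h_j-h_i,\qquad u_{ij}+u_{ji}=\sigma_i+\sigma_j.\tag{9}$$
Since $\mathcal L(M)\ge2N\log\eta$, we may assume that $\Sigma\le C_*N$, where $C_*=2|U(z)|+2\log(1/\eta)$.

By the definition of $y$, we have $\sum T_{ij}e^{-u_{ij}}=N$. Combine this with (8) and the inequality $u\ge-\ell-e^{-\ell-u}$. For $\Pi\in\{P,Q\}$ and every set $E$ of pairs, we get
$$\sum_E\Pi_{ij}u_{ij}\ge-\ell\,\Pi(E)-\gamma N.\tag{10}$$

*Step 1: an a priori bound.* Put
$$\mathcal E=\sum Q_{ij}|u_{ij}|,\qquad\mathcal D=\sum|\sigma_i|+\sum Q_{ij}|h_i-h_j| .$$
If $j\in L$, then $y_j\ge tx_j$, so $\sigma_j\ge\log t$. By (9),
$$\sigma_i^+\le|u_{ij}|+|u_{ji}|+|\log t|\quad(j\in L),$$
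$$\sigma_i^-\le|u_{ij}|+|u_{ji}|+\sigma_j^+\quad(\text{all }j).$$
Multiply these inequalities by $P_{ij}$ and sum. By (8) and (E1),
$$\frac p4\sum\sigma_i^+\le2c_0^{-2}\mathcal E+2N|\log t|,\qquad\frac12\sum\sigma_i^-\le2c_0^{-2}\mathcal E+2\sum\sigma_i^+ .$$
Since $|h_i-h_j|\le|u_{ij}|+|\sigma_j|$, it follows that $\mathcal D\le C_1(\mathcal E+N)$. The constant $C_1$ depends on $\gamma$ but not on $\Lambda$ or $\delta$.

Apply (E2) to the level sets $\{i:h_i>s\}$ and integrate over $s$. This gives
$$\Big|\sum Q_{ij}(h_j-h_i)\Big|\le\delta\sum Q_{ij}|h_i-h_j| .$$
Together with (9) and (E1), we obtain
$$\Big|\sum Q_{ij}u_{ij}-\Sigma\Big|\le\delta\mathcal D.\tag{11}$$
As $|u|\le u+2e^{-u}$, we have $\mathcal E\le(C_*+2C_0)N+\delta\mathcal D$. If $\delta C_1\le1/2$, then
$$\mathcal D\le C_2N,\qquad C_2:=2C_1(C_*+2C_0+1).\tag{12}$$

Put $K=C_2/\gamma$. Choose $\Lambda\ge K$ large, and then $\delta\le1/(2C_1)$ small, so that
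$$\delta(C_2+1)\le\gamma,\qquad e^{2\Lambda}\delta\le\eta^4,\qquad\vartheta:=\frac{4C_2}\Lambda+6\delta\le\min(\gamma,e^{-K}\eta^4).\tag{13}$$

*Step 2: removing exceptional indices.* Let
$$A_0=F\cup H\cup\{i:|\sigma_i|>K\},$$
so that $|A_0|\le5\gamma N$. Enlarge $A_0$ to a set $A$ by adding the $|A_0|$ indices outside it with the largest positive $\sigma_i$. If there are fewer such indices, add them all. Then $|A|\le10\gamma N$.

Let $E_0$ be the set of ordered pairs meeting $A_0$. By (9) and the symmetry of $P$,
$$\sum_{E_0}P_{ij}u_{ij}=\sum_{i\in A_0}P(i,[N])\,\sigma_i+\sum_{i\notin A_0}P(i,A_0)\,\sigma_i .$$
The weights $P(i,A_0)/(1+\delta)$ lie in $[0,1]$ and have total at most $|A_0|$. So the last sum is at most $(1+\delta)\sum_{A\setminus A_0}\sigma_i$. The whole right side is therefore at most $\sum_A\sigma_i+\delta\mathcal D$.

Since $P(E_0)\le20\gamma N$, inequality (10) yields
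$$\sum_{i\in A}\sigma_i\ge-O(\gamma\ell N).\tag{14}$$

*Step 3: reduction to a configuration.* Let $V=[N]\setminus A$ and $n=|V|$. Cut $\mathbb R$ into intervals of length $\Lambda$. Put $i,j\in V$ in the same class if $h_i,h_j$ lie in the same interval.

For a uniformly random offset of the intervals, $i$ and $j$ are separated with probability at most $|h_i-h_j|/\Lambda$. By (12), we can fix an offset such that $Q(\mathrm{Cut})\le C_2N/\Lambda$.

Let $\alpha_i$ be $h_i$ minus the left endpoint of its interval, and let $\beta_i=\alpha_i+\sigma_i$. This is a configuration, and $u_{ij}=\beta_j-\alpha_i$ within each class.

For distinct $i,j\in V$ we have $Q_{ij}=b\hat s_{ij}$. Using (E3) and $V\cap H=\emptyset$, we get
$$S(\mathrm{Cut})\le\vartheta N,\qquad\sum_{\rm Cut}|X_{ij}|^2\le\vartheta N.\tag{15}$$

Recall that $Y=X-z$ on $V\times V$. If $(i,j)\in\mathrm{Cut}$ and $h_i<h_j$, then $|M_{ij}|^2\le e^K|X_{ij}|^2$. By (13) and (15), these entries form a matrix of Hilbert–Schmidt norm at most $\eta^2\sqrt N$.

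Deleting them from $M_{VV}$ leaves a block triangular matrix. Its block diagonal part differs from $\hat M$ by at most $(e^{2\Lambda}\delta N)^{1/2}\le\eta^2\sqrt N$ in Hilbert–Schmidt norm. Applying (L1), (L3), (L2), (L3) and (E3), in this order, gives
$$\mathcal L(M)\ge\log\mathbb Ee^{\mathcal L(\hat M)}-3\eta N-O(\gamma N).\tag{16}$$

*Step 4: a permanent.* Let $a_{ij}=\mathbb E|\hat M_{ij}|^2$, with the configuration held fixed. Then $a_{ij}=s_{ij}e^{-u_{ij}}$ on $\mathrm{In}$, and $a_{ii}\ge te^{-\sigma_i}$.

Two different bijections $I\to J$ differ in an off-diagonal entry, and such entries are centered. Hence $\mathbb E|\det\hat M_{IJ}|^2=\operatorname{per}a_{IJ}$. By (7) and the bound $l!\le n^l$ for $l=n-|I|$,
$$\mathbb Ee^{\mathcal L(\hat M)}=\sum_{|I|=|J|}\eta^{2(n-|I|)}\operatorname{per}a_{IJ}\ge\operatorname{per}(a_{ij}+\eta^2/n).$$

Let $\tau=\min(t,1)$. Define $B^0_{ii}=\tau$, $B^0_{ij}=(1-\tau)b\,s_{ij}$ on $\mathrm{In}$, and $B^0_{ij}=0$ on $\mathrm{Cut}$. Write its row and column sums as $1-r_i$ and $1-r'_j$, so that $r_i,r_j'\in[0,1-\tau]$. Since
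$$S(\mathrm{In})\ge N-2|A|-S(\mathrm{Cut})-N/W,$$
the total deficiency $\Delta=\sum r_i=\sum r'_j$ is $O(\gamma N)$. We claim that
$$\log\mathbb Ee^{\mathcal L(\hat M)}\ge2nU(z)+\Delta\log\frac{\eta^2\Delta}n-\sum B^0_{ij}u_{ij}.\tag{17}$$

If $t\ge1$, then $B^0=I$ and $\Delta=0$, and the identity permutation gives (17).

Let $t<1$. Put $B^1_{ij}=r_ir'_j/\Delta$, or $B^1=0$ if $\Delta=0$. Then $B=B^0+B^1$ is doubly stochastic. We apply (T2) to $B$ and $(a_{ij}+\eta^2/n)$. By the log-sum inequality, the first sum in (T2) is at least the sum of the following two terms:
$$\sum B^0_{ij}\log\frac{a_{ij}}{B^0_{ij}}\ge-\sum B^0_{ij}u_{ij}-\big(n(1-t)-\Delta\big)\log(1-t),$$
$$\sum B^1_{ij}\log\frac{\eta^2}{nB^1_{ij}}\ge\Delta\log\frac{\eta^2\Delta}{n(1-t)} .$$
The derivative of $(1-s)\log(1-s)$ is at least $-1$, and $B\ge tI$ entrywise. So the second sum in (T2) is at least
$$n(1-t)\log(1-t)-n(1-t).$$
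Adding the three bounds proves (17), because $2U(z)=t-1$.

*Step 5: the linear terms.* We have
$$\Sigma-\sum B^0_{ij}u_{ij}=\tau\sum_{i\in A}\sigma_i+(1-\tau)\Big(\Sigma-b\sum_{\rm In}s_{ij}u_{ij}\Big).$$
The first term is bounded below by (14). By (E3) and (11)–(13), the expression in parentheses is at least
$$\sum_{(i,j)\notin\mathrm{In}}Q_{ij}u_{ij}-\gamma N .$$
The pairs outside $\mathrm{In}$ have total $Q$-weight at most $4|A|+Q(\mathrm{Cut})=O(\gamma N)$. By (10), this expression is also at least $-O(\gamma\ell N)$.

Combining these bounds with (9), (16) and (17) gives
$$\Psi(x)\ge2NU(z)-3\eta N-O\big(\gamma\log(1/\gamma)\,N\big).$$
The implied constant does not depend on $\gamma$. A sufficiently small $\gamma$ proves the proposition. $\square$

## 6. Proof of Theorem 1

**Lower tail.** Fix $\eta\in(0,1/2)$ and choose parameters as in Proposition 7. Apply Lemma 5 conditionally on the $\sigma$-field in Proposition 4. With Lemma 6 and Proposition 7, this gives
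$$\log|\det(Y+G)|^2\ge2NU(z)-8\eta N$$
with probability at least $1-e^{-cW}$. Take $r^2=\exp(2NU(z)-9\eta N)$. By Proposition 4,
$$\mathbb P\big(|\det(X-z)|\le r\big)\le e\,\mathbb E\phi\big(\det(Y+G)/r\big)\le e\big(e^{-cW}+\exp(-e^{\eta N})\big).$$
Since $\eta$ is arbitrary, this proves the lower tail in (1).

**Upper tail.** This part is known [HS, Section 2], and we recall the argument. The identity
$$\mathbb E|\det(X-z)|^2=\operatorname{per}(S+tI)$$
holds for every entry law. So we may compute this second moment with a complex Gaussian matrix $X'$ having profile $S$. By (L3) and Gaussian concentration,
$$\log\operatorname{per}(S+tI)\le\log\mathbb Ee^{\mathcal L(X'-z)}\le\mathbb E\mathcal L(X'-z)+\frac N{\eta^2W}.$$

Wick's formula writes the expected normalized trace of a word in $X',X'^*$ as a sum over pairings. Each pairing defines a connected graph. A tree contributes 1, by removing leaves and using double stochasticity. Any other graph contributes at most $1/W$.

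The limiting moments are therefore those of the Ginibre ensemble. By (T4),
$$\frac1N\mathbb E\mathcal L(X'-z)\to\int\log(s^2+\eta^2)\,d\nu_z(s).$$
The right side decreases to $2U(z)$ as $\eta\downarrow0$. Thus $\mathbb E|\det(X-z)|^2\le e^{2NU(z)+o(N)}$. Markov's inequality and $W\le N$ complete the proof of (1).

**The circular law.** Let $U_N(z)=N^{-1}\log|\det(X-z)|$. The bounds in (1) are summable in $N$. By Borel–Cantelli and Fubini, almost surely $U_N\to U$ almost everywhere.

We also have $\mathbb E|\det(X-z)|^2\le(1+|z|^2)^N$. Integrate this over disks, and apply Markov's inequality, Borel–Cantelli and the sub-mean value inequality. It follows that almost surely the subharmonic functions $U_N$ are uniformly bounded above on each compact set.

Such a sequence either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ [Hö, Theorem 4.1.9]. Applying this to every subsequence shows that $U_N\to U$ in $L^1_{\rm loc}$.

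Taking Laplacians, $\mu_X$ converges vaguely to the uniform measure on the unit disk. The limit is a probability measure, so the convergence is weak. $\square$

## References

[BC] C. Bordenave and D. Chafaï, *Around the circular law*, Probab. Surv. 9 (2012).

[G1] L. Gurvits, *Van der Waerden/Schrijver–Valiant like conjectures and stable (aka hyperbolic) homogeneous polynomials: one theorem for all*, Electron. J. Combin. 15 (2008).

[G2] L. Gurvits, *Unleashing the power of Schrijver's permanental inequality with the help of the Bethe approximation*, Electron. Colloq. Comput. Complex. (2011).

[GZ] A. Guionnet and O. Zeitouni, *Concentration of the spectral measure for large matrices*, Electron. Commun. Probab. 5 (2000).

[H1] Y. Han, *The circular law for non-Hermitian random band matrices up to bandwidth $N^{2/3+c}$*, arXiv:2508.18143.

[H2] Y. Han, *The circular law for non-Hermitian random band matrices: optimal bandwidth, periodic profile and discrete law*, arXiv:2609.01295.

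[Ha] G. Halász, *Estimates for the concentration function of combinatorial number theory and probability*, Period. Math. Hungar. 8 (1977).

[HKS] Z. Hunter, M. Kwan and L. Sauermann, *Exponential anticoncentration of the permanent*, arXiv:2509.22577.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

[HS] Y. Han and Z. Song, *A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices*, arXiv:2611.25547.

[JJLO] V. Jain, I. Jana, K. Luh and S. O'Rourke, *Circular law for random block band matrices with genuinely sublinear bandwidth*, J. Math. Phys. 62 (2021).

[Ka] D. Karger, *Random sampling in cut, flow, and network design problems*, Math. Oper. Res. 24 (1999).

[KKS] J. Kahn, J. Komlós and E. Szemerédi, *On the probability that a random ±1-matrix is singular*, J. Amer. Math. Soc. 8 (1995).

[Sc] A. Schrijver, *Counting 1-factors in regular bipartite graphs*, J. Combin. Theory Ser. B 72 (1998).

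[Ta] T. Tao, *Topics in Random Matrix Theory*, American Mathematical Society, 2012.

[Ti] K. Tikhomirov, *On pseudospectrum of inhomogeneous non-Hermitian random matrices*, preprint (2023).

[Wa] D. Wagner, *Multivariate stable polynomials: theory and applications*, Bull. Amer. Math. Soc. 48 (2011).
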